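\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The equation of state of hard discs on the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study a gas of non-overlapping metric balls on the Brownian
  sphere, the surface fluctuating together with the gas. On random
  surfaces, exact solutions of hard-core models were known for lattice
  particles which exclude their nearest neighbors. Here we compute the
  pressure of the continuum gas at every positive activity, as a
  parametric curve involving two elliptic integrals. We prove that it
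  is analytic, so that the model has no phase transition. The proof
  rests on a bijective decomposition of quadrangulations carrying any
  number of disjoint balls, which reduces their enumeration to three
  algebraic equations for each radius. We also obtain the exponential
  rate of the probability that many uniform points of the Brownian
  sphere stay far from one another.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

\paragraph{Context and motivations.}

A gas of hard spheres has a single rule: two particles may not
overlap. Its equation of state, which gives the pressure as a function
of the activity, was computed in dimension one by Tonks~\cite{Ton36}.
In the Euclidean plane, simulations show that hard discs freeze at
high density~\cite{AlWa62,BeKr11}. To our knowledge, no formula for
their pressure is known, and it is undecided whether it is analytic.
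The exact solutions available in two dimensions concern lattice
substitutes, such as Baxter's hard hexagons~\cite{Bax80}. In the
hyperbolic plane, a phase transition was recently established by
Bowen, Michelen and Perkins~\cite{BMP26}.

Since Kazakov's solution of the Ising model~\cite{Kaz86}, such
questions have also been asked in two-dimensional quantum gravity,
where one sums over all planar maps instead of fixing a lattice. Hard
dimers were solved in this setting by Staudacher~\cite{Sta90}, and
hard particles by Bouttier, Di Francesco and Guitter~\cite{BDG02}, with
later bijective derivations in~\cite{BMS02,BDG07}. It was found
in~\cite{BDG02} that hard particles do not crystallize on
unconstrained trivalent or tetravalent maps, but do so on bipartite
ones. In all these works the exclusion rule can be checked edge by
edge, so its range vanishes when the maps are rescaled to their
continuum limit, the Brownian sphere~\cite{LG13,Mie13}.

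Hard \emph{discs} on the Brownian sphere require an exclusion rule of
macroscopic range, which involves all the distances between an
unbounded number of points. The exact distance laws for two
points~\cite{AmWa95,BDG03} and three points~\cite{BG08} only give
access to the second and third virial coefficients. In this paper we
determine the whole equation of state, and we answer the question of a
phase transition in the negative. As in the works on random maps just
cited, the partition function is averaged over the surface. We make no
claim about a frozen sample of the Brownian sphere, nor about the
Euclidean plane.

\paragraph{Overview.}

A \emph{quadrangulation} is a planar map whose faces all have degree
four. A map is \emph{rooted} if one of its corners is distinguished.
Take a uniform rooted quadrangulation with $n$ faces, multiply its
graph distance by $(3A/4n)^{1/4}$, and give the mass $A/4n$ to each
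corner. As $n\to\infty$ we obtain the \emph{Brownian sphere of area
  $A$}. (This area is $3/2$ times the volume in the more common
normalization by $(9/8n)^{1/4}$.) We use the theorem of
Le~Gall~\cite{LG13} and Miermont~\cite{Mie13} in the following form:
for each $k$, the rescaled distances between $k$ independent uniform
corners converge jointly in law to the distances between $k$
independent uniform points of the Brownian sphere.

Fix a radius $r>0$. Let $\pi_k(A)$ be the probability that these $k$
points are pairwise at distance larger than $2r$, with
$\pi_0=\pi_1=1$. It is nonincreasing in $k$ and, by scaling,
nondecreasing in $A$. The partition function of hard discs with
\emph{activity} $\lambda$, and their \emph{pressure}, are
\begin{equation}
  \label{eq:Zdef}
  Z_A(\lambda)=\sum_{k\geq0}\frac{(\lambda A)^k}{k!}\,\pi_k(A),
  \qquad
  P(\lambda)=\lim_{A\to\infty}\frac1A\log Z_A(\lambda).
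\end{equation}
Let $\alpha_\infty=0.5231\ldots$ be the positive root of
$12960\alpha^3+15237\alpha^2+1696\alpha=6912$. For
$0<\alpha<\alpha_\infty$, we set
\begin{equation}
  \beta(\alpha)=\alpha+\frac34\alpha^2,\qquad
  V_\alpha(x)=x^3-\beta(\alpha)x+\frac{16\alpha+17\alpha^2+16\alpha^3}{64}.
\end{equation}
The polynomial $V_\alpha$ is positive on $[0,\infty)$,
see~\eqref{eq:discr} below, and we define
\begin{equation}
  \tau(\alpha)=\frac12\int_{1-\alpha}^\infty\frac{dx}{V_\alpha(x)^{1/2}},
  \qquad
  I(\alpha)=\int_{1-\alpha}^\infty\frac{dx}{V_\alpha(x)^{3/2}}.
\end{equation}
Our main result is the following.

\begin{thm}
  \label{thm:main}
  The limit $P(\lambda)$ exists for every $\lambda>0$, and $P$ is real
  analytic on $(0,\infty)$. It is given by
  \begin{equation}
    \label{eq:eos}
    P\,r^4=\beta(\alpha)\,\tau(\alpha)^4,\qquad
    \lambda\,r^4=\alpha\,\tau(\alpha)^4
    \left(\frac{8}{8-15\alpha}+\frac{\beta(\alpha)I(\alpha)}{16}\right),
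  \end{equation}
  where the second relation defines an increasing bijection
  $\alpha\mapsto\lambda$ from $(0,\alpha_\infty)$ onto $(0,\infty)$.
  Moreover, for every $\lambda>0$ there exists $C(\lambda)>0$ such
  that
  \begin{equation}
    \label{eq:exponent}
    \int_0^\infty A^{-7/2}e^{-\mu A}\,Z_A'''(\lambda)\,dA\;\sim\;
    \frac{C(\lambda)}{\sqrt{\mu-P(\lambda)}}
    \qquad\text{as }\mu\downarrow P(\lambda).
  \end{equation}
\end{thm}

Let us comment on this statement. The weight $A^{-7/2}dA$ is that of
unrooted spheres of area $A$. An ideal gas has $Z_A=e^{\lambda A}$ and
$P=\lambda$, and it satisfies~\eqref{eq:exponent} with the same
exponent. Thus the string susceptibility exponent keeps its pure
gravity value $-1/2$ at all densities. Expanding~\eqref{eq:eos} at the
two ends of the curve gives
\begin{equation}
  \label{eq:ends}
  P(\lambda)=\lambda-\frac87r^4\lambda^2+O(\lambda^3)\quad(\lambda\to0),
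  \qquad
  P(\lambda)\sim\frac{(\log\lambda)^4}{48\,r^4}\quad(\lambda\to\infty).
\end{equation}
In particular the density $\lambda P'(\lambda)$ is unbounded. There is
no close packing, since a ball of a fluctuating surface may have an
arbitrarily small area.

The proof starts on the lattice. We cut the balls out of a
quadrangulation, which produces pieces that we call \emph{tiles}. What
remains is a collection of bipartite maps, in which the tiles appear
as extra faces. The cutting follows the edge-by-edge convention of
Budd's peeling process~\cite{Bud16}, and the use of self-consistent
face weights is borrowed from the gasket decomposition of loop
models~\cite{LGM11,BBG12}. Tiles are counted by the recursion
of~\cite{BDG03}, with a new boundary condition. The main observation
is that the weight of an extra face of degree $2\ell$ is $\ell$ times a
geometric sequence, whatever the radius. This leaves only three
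unknowns.

Tiles and bipartite maps are glued along a tree. In models with such a
structure, the tree may become critical before the maps do, and the
surface then degenerates into a branched polymer~\cite{DDSW90,FlSa24}.
The analytic part of the proof shows that this never happens for hard
discs.

\paragraph{Outline.}

Section~\ref{sec:lattice} solves the lattice model for an arbitrary
radius, see Theorem~\ref{thm:lattice}. Section~\ref{sec:limit} takes
its scaling limit, at each order in the activity.
Section~\ref{sec:solve} follows the solution of the limiting equations
up to its first singularity, and completes the proof of
Theorem~\ref{thm:main}. Section~\ref{sec:stats} proves~\eqref{eq:ends}
and gives the probabilistic consequences. Open questions are listed in
Section~\ref{sec:conc}.

\section{Hard particles on quadrangulations}
\label{sec:lattice}

\subsection{Preliminaries: bipartite maps and mobiles}
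\label{sec:prelim}

We collect here the classical results that we need.

\paragraph{Maps with a boundary.}

Given formal weights $q_1,q_2,\ldots$, let
\begin{equation}
  \label{eq:phigen}
  \varphi(s)=s-\sum_{\ell\geq1}\binom{2\ell-1}{\ell}q_\ell s^\ell,
\end{equation}
and let $R=1+\cdots$ be the series such that $\varphi(R)=1$. The
generating function of rooted bipartite planar maps with root face of
degree $2\ell$, with a weight $q_i$ for every other face of degree
$2i$, is
\begin{equation}
  \label{eq:disc}
  \binom{2\ell}{\ell}\int_0^R s^\ell\varphi'(s)\,ds .
\end{equation}
Indeed, with an extra weight $t$ per vertex, its derivative in $t$ is
$\binom{2\ell}{\ell}\varphi^{-1}(t)^\ell$, see~\cite{BDG04,BG12}.

\paragraph{Mobiles.}

A \emph{mobile} is a plane tree in which labeled vertices alternate
with unlabeled ones, called \emph{nodes}. The labels are positive
integers, and decrease by at most one from each neighbor of a node to
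the next in clockwise order. Given a rooted bipartite planar map, label
each vertex by its distance to the root vertex. Put a node in each
face, and join it to every corner which is followed clockwise by a
smaller label. By~\cite{BDG04}, this is a bijection onto mobiles rooted
at a corner of label $1$. A face of degree $2\ell$ becomes a node of
degree $\ell$, and the smallest label around the face is one less than
the smallest label around the node.

\paragraph{Quadrangulations.}

The number $Q_n$ of rooted quadrangulations with $n$ faces
satisfies~\cite{Tut63}
\begin{equation}
  \label{eq:tutte}
  Q_n\sim\frac{2}{\sqrt\pi}\,12^n n^{-5/2}.
\end{equation}
For $0<g<1/12$, let $\gamma=1-12g$ and $R^\circ=2/(1+\sqrt\gamma)$, and
define $\kappa>0$ by $1+2\cosh2\kappa=1/(g(R^\circ)^2)$. It is shown
in~\cite{BDG03} that the sequence
\begin{equation}
  \label{eq:Rcirc}
  R_j^\circ=R^\circ\left(1-\frac{\sinh\kappa\,\sinh2\kappa}
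    {\sinh((j+1)\kappa)\,\sinh((j+2)\kappa)}\right)
\end{equation}
solves the recursion
\begin{equation}
  \label{eq:rec}
  R_0=0,\qquad R_j=\frac1{1-g(R_{j-1}+R_j+R_{j+1})}
\end{equation}
for all $j\geq1$, and that
\begin{equation}
  \label{eq:R1circ}
  R_1^\circ=1+\sum_{n\geq1}Q_ng^n=\frac43\,\frac{1+2\sqrt\gamma}{(1+\sqrt\gamma)^2}.
\end{equation}

\subsection{Configurations and tiles}

Fix an integer $N\geq1$, and let $x$ be a vertex of a bipartite planar
map. A vertex is \emph{close} to $x$ if it is at distance at most $N-1$
from $x$. An edge is \emph{deep} if it has a close endpoint. The
\emph{ball} $B(x)$ is the set of faces incident to a close vertex. In a
quadrangulation, two vertices of a face are at distance at most two,
and therefore
\begin{equation}
  \label{eq:sandwich}
  d(x,y)\geq2N+1\;\Longrightarrow\;B(x)\cap B(y)=\varnothing
  \;\Longrightarrow\;d(x,y)\geq2N .
\end{equation}
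For the second implication, note that a shorter geodesic would contain
an edge which is deep for both $x$ and $y$.

A \emph{configuration} is a quadrangulation with a set of corners,
called \emph{particles}, whose vertices have pairwise disjoint balls. A
\emph{configuration with a boundary} is defined in the same way on a
rooted map whose root face has an arbitrary even degree, with the
requirement that the root face belongs to no ball. We give a weight
$\nu$ to each particle, and a weight $g$ to each face other than the
boundary. We denote by $W_\ell$ the generating function of
configurations with a boundary of degree $2\ell$, with $W_0=1$. We
denote by $F$ that of rooted configurations whose root corner is a
particle, this particle receiving no weight.

A \emph{tile} is a rooted bipartite planar map with the three
properties below. Here, close vertices, deep edges and the ball are
those of the root vertex, and the faces outside the ball are called
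\emph{holes}.
\begin{itemize}
\item[(T1)] Every face of the ball has degree four.
\item[(T2)] Every edge which is not deep is incident to a hole.
\item[(T3)] Every vertex has at most one corner in a hole.
\end{itemize}
We denote by $T(w_1,w_2,\ldots)$ the generating function of tiles, with
a weight $g$ per face of the ball and $w_\ell$ per hole of degree
$2\ell$, and we write $\partial_\ell T=\partial T/\partial w_\ell$.

\subsection{Decomposing a configuration}

\begin{prop}
  \label{prop:decomp}
  We have $F=T(W_1,W_2,\ldots)$. Furthermore, $W_\ell$ is equal
  to~\eqref{eq:disc} for the weights
  \begin{equation}
    \label{eq:weights}
    q_\ell=g\,\mathbf 1_{\ell=2}+2\ell\,\nu\,(\partial_\ell T)(W_1,W_2,\ldots).
  \end{equation}
\end{prop}

\begin{proof}
  Let $x$ be the vertex of a particle in a configuration $M$, with or
  without boundary. Take the faces of $B(x)$ as separate polygons, and
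  glue them along the deep edges only. Each close vertex keeps its
  whole cycle of faces, so we get a connected surface. Its interior
  embeds in the sphere as the union $\Omega(x)$ of the open faces of
  $B(x)$, of the open deep edges, and of the vertices incident to deep
  edges only. Hence the surface has genus zero. Cap each of its
  boundary circles with a face. The resulting map has the same close
  vertices and the same ball as $M$. It is a tile: (T1) and (T2) hold
  by construction, and (T3) holds because the boundary of a surface
  consists of disjoint simple curves.

  Conversely, since a hole is simple, we may glue it side by side to
  any face of the same degree in another planar map, and obtain a
  planar map. The gluing is determined by one pair of matching sides,
  and it only identifies vertices incident to these two faces. If
  neither face belongs to a ball, then no path of length at most $N-1$
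  starting at a particle meets these vertices. Hence all balls and
  tiles are left unchanged, both by the gluing and by the reverse
  cutting.

  By the Jordan curve theorem, the complement of $\Omega(x)$ has one
  component for each hole. Each component is a planar map with one new
  face, and $M$ is recovered by gluing these faces to the holes. When
  $x$ is the root particle, the components are arbitrary
  configurations with a boundary. This proves the first claim.

  Suppose now that $M$ has a boundary. The sets $\Omega(x)$ are open
  and disjoint. Remove them all, and let $M_0$ be the map formed by the
  vertices and edges of the component containing the root face.
  Consider a face of $M_0$ which is not a face of this component. A
  thin collar inside its contour is connected and is covered by the
  sets $\Omega(x)$, so it lies in a single one, where it runs along one
  hole. This face is therefore filled by a tile glued along a hole, the
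  other holes being filled by configurations with a boundary. If the
  face has degree $2\ell$, these fillings are counted by the second
  term of~\eqref{eq:weights}, the factor $2\ell$ accounting for the
  choice of the matching side. Every other non-root face of $M_0$ is a
  quadrangle of $M$ and has weight $g$. Finally, by the second
  paragraph, any rooted bipartite map with any such fillings gives a
  configuration with a boundary, from which it is recovered as $M_0$.
\end{proof}

\subsection{Counting tiles}

\begin{prop}
  \label{prop:tiles}
  Let $\omega(s)=1+\sum_{\ell\geq1}w_\ell s^\ell$. There exist power
  series $R_1,\ldots,R_N$ and $S$ in $g,w_1,w_2,\ldots$ such that
  $R_1=1+T$, the recursion~\eqref{eq:rec} holds for $1\leq j\leq N-1$,
  and
  \begin{equation}
    \label{eq:bc}
    S=\frac1{1-g(R_{N-1}+R_N)},\qquad R_N=S\,\omega(gS).
  \end{equation}
\end{prop}

\begin{proof}
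  We claim that the mobiles of tiles are characterized by the following
  conditions.
  \begin{itemize}
  \item[(M1)] There are two kinds of nodes: those of degree two with a
    neighbor of label at most $N$, and those whose neighbors all have
    label $N+1$.
  \item[(M2)] Every vertex of label $N+1$ has exactly two neighbors,
    one of each kind.
  \item[(M3)] Every vertex of label $N$ shares a node with at most one
    vertex of label $N+1$.
  \end{itemize}

  Consider a non-deep edge in a tile. If it had holes on both sides,
  then by (T3) both its endpoints would have degree one. The map would
  be reduced to this edge, which would be deep. So the edge separates a
  hole from a quadrangle of the ball, and the labels of this quadrangle
  must be $N-1,N,N+1,N$. It follows that the labels around a hole
  alternate between $N$ and $N+1$, which gives (M1). Around a vertex of
  label $N+1$, holes and quadrangles alternate, so by (T3) this vertex
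  has degree two. All its corners are followed by a smaller label,
  which gives (M2).

  Conversely, assume (M1) and (M2). Then (T1) holds and all labels are
  at most $N+1$. A vertex of label $N+1$ has exactly two corners, one
  in a hole and one in a quadrangle of the ball. This gives (T2), as
  well as (T3) except possibly at vertices of label $N$.

  Let $v$ have label $N$. Call \emph{special} a corner of $v$ lying in
  a quadrangle with labels $N-1,N,N+1,N$. Each hole corner of $v$ lies
  between two special corners, and each special corner is adjacent to
  exactly one hole corner. Of the two special corners flanking a hole
  corner, one is followed clockwise by the label $N-1$ and the other by
  the label $N+1$, so exactly one carries an edge of the mobile. The
  number of hole corners of $v$ is thus the number of vertices of label
  $N+1$ sharing a node with $v$. Hence (T3) at label $N$ is equivalent
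  to (M3), and the claim is proved.

  For $1\leq j\leq N$, let $R_j$ count the mobiles satisfying
  (M1)--(M3) and rooted at a corner of label $j$, including the single
  vertex. Let $S$ count those with $j=N$ whose root shares no node with
  a vertex of label $N+1$. Decomposing at the root
  gives~\eqref{eq:rec} and the expression of $S$. A mobile counted by
  $R_N-S$ has exactly one branch leading from the root to a hole, and
  the branches on each side of it contribute a factor $S$. If this hole
  has degree $2\ell$, each of the $\ell-1$ other neighbors of its node
  contributes a factor $gS$, by (M2) and (M3). Therefore
  $R_N=S+gS^2\sum_{\ell\geq1}w_\ell(gS)^{\ell-1}$.
\end{proof}

\subsection{Enumerative consequences}

Solving~\eqref{eq:rec} for $R_{j+1}$ expresses $R_2,\ldots,R_N$ as
rational functions of $g$ and $R_1$. The same is then true of
\begin{equation}
  \label{eq:XDelta}
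  X=\frac1{4g}-\frac{R_{N-1}+R_N}{4},\qquad
  \Delta=\frac{R_N-R_{N-1}}{2}.
\end{equation}
We use a dot for the derivative with respect to $R_1$. Given two more
unknowns $R$ and $h$, we set
\begin{equation}
  \label{eq:phiG}
  \begin{split}
  \varphi(s)&=s-3gs^2-\frac{hs}{(1-s/X)^{3/2}},\\
  G(Y)&=\frac1{4gY}\int_0^R\frac{\varphi'(s)\,ds}{\sqrt{1-s/Y}}+2Y-\frac1{2g}.
  \end{split}
\end{equation}
The derivative $G'$ is taken in $Y$, with $\varphi$ and $R$ fixed. Both
$G(X)$ and $G'(X)$ are algebraic in $g,X,R,h$, as can be read
from~\eqref{eq:Gexplicit} below.

\begin{thm}
  \label{thm:lattice}
  Let $N\geq1$ and $0<g<1/12$. The coefficients of $R_1=1+F$ as a power
  series in $\nu$ are finite. There exist power series $R$ and $h$ in
  $\nu$ such that
  \begin{equation}
    \label{eq:lattice}
    \Delta=G(X),\qquad \varphi(R)=1,\qquad
    8gX^2h\,\bigl(\dot\Delta-G'(X)\dot X\bigr)=\nu .
  \end{equation}
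  At $\nu=0$ we have $(R_1,R,h)=(R_1^\circ,R^\circ,0)$ and $X>R^\circ$.
\end{thm}

\begin{proof}
  We first treat $g$ as a formal variable. Differentiating the relation
  $R_N=S\omega(gS)$ with respect to $w_\ell$ gives
  \begin{equation}
    \mathcal J\,\partial_\ell T=S\,(gS)^\ell,\qquad
    \mathcal J=\dot R_N-\bigl(\omega(gS)+gS\,\omega'(gS)\bigr)\dot S .
  \end{equation}
  Since $\mathcal J$ does not depend on $\ell$, we have
  $\partial_\ell T=(gS)^{\ell-1}\partial_1T$. We now substitute
  $w_\ell=W_\ell$ and put $h=2\nu\,\partial_1T$. As $gS=1/(4X)$, we get
  $8gX^2h\mathcal J=\nu$, and the weights~\eqref{eq:weights} become
  \begin{equation}
    q_\ell=g\,\mathbf 1_{\ell=2}+\ell\,h\,(4X)^{1-\ell}.
  \end{equation}
  By the identity
  $\sum_{\ell\geq1}\ell\binom{2\ell-1}{\ell}y^{\ell-1}=(1-4y)^{-3/2}$,
  the function~\eqref{eq:phigen} is then the function $\varphi$
  of~\eqref{eq:phiG}. We define $R$ by $\varphi(R)=1$.
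  Summing~\eqref{eq:disc} over $\ell$ gives
  \begin{equation}
    \frac1{4gY}\,\omega\Bigl(\frac1{4Y}\Bigr)=G(Y)+\frac1{2g}-2Y .
  \end{equation}
  Since $1/(2g)-2X=(R_{N-1}+R_N)/2$, we obtain
  $R_N-S\omega(gS)=\Delta-G(X)$ and
  $\mathcal J=\dot\Delta-G'(X)\dot X$. This proves~\eqref{eq:lattice}
  formally.

  It remains to give $g$ a numerical value. The coefficient of
  $\nu^kg^n$ in $F$ is at most $Q_n(4n)^k$. A tile has no more holes
  than quadrangles in its ball, so $h$ is bounded coefficientwise by
  $2\nu g\,\partial F/\partial g$. Hence the coefficients of $\nu^k$ in
  $F$ and $h$ converge for $|g|<1/12$. At $\nu=0$ we have
  $R_j=R_j^\circ<R^\circ$ and $6gR^\circ<1$, so that
  $X>1/(4g)-R^\circ/2>R^\circ$ and $\varphi'(R^\circ)>0$. The
  coefficients of $R$, which are determined recursively by
  $\varphi(R)=1$, are therefore analytic in $g\in(0,1/12)$, and so are
  those of both sides of~\eqref{eq:lattice}. These identities hold for
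  small $g$, hence on the whole interval.
\end{proof}

\section{Passing to the scaling limit}
\label{sec:limit}

Throughout this section we fix $r>0$ and a parameter $\mu>0$, which
will be conjugate to the area. We set $z_0=\sqrt{\mu/3}$ and
$E_0=2z_0^3$.

\subsection{A family of Weierstrass functions}

Let $\wp(t;E)$ be the Weierstrass function with invariants $4\mu$ and
$-4E$. It satisfies
\begin{equation}
  \label{eq:wp}
  \partial_t^2\wp=6\wp^2-2\mu,\qquad
  (\partial_t\wp)^2=4(\wp^3-\mu\wp+E),
\end{equation}
and it is the only solution such that $\wp=t^{-2}+O(1)$ as
$t\downarrow0$. Its expansion starts with
$t^{-2}+\mu t^2/5-Et^4/7$. We write
\begin{equation}
  z=\wp(r;E),\qquad p=-\tfrac12\,\partial_t\wp(r;E).
\end{equation}
For $E=E_0$ the cubic equals $(\wp-z_0)^2(\wp+2z_0)$, and $z$ takes the
value $\bar z=z_0+3z_0/\sinh^2(\sqrt{3z_0}\,r)$. For $E>E_0$ the cubic
is positive on $[0,\infty)$. Hence there exists $E_1>E_0$ such that,
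for $E\in[E_0,E_1)$, we have $\wp>0$ and $\partial_t\wp<0$ on $(0,r]$,
together with
\begin{equation}
  \label{eq:time}
  r=\frac12\int_z^\infty\frac{dx}{\sqrt{x^3-\mu x+E}},
\end{equation}
and such that $z\to0$ as $E\uparrow E_1$. On this interval we define
\begin{equation}
  D=-\partial_Ez,\qquad m=2\,\partial_Ep/D .
\end{equation}

\begin{lem}
  \label{lem:riccati}
  For $E\in[E_0,E_1)$ we have $D>0$ and $m>\sqrt{12z}$. We may
  therefore view $E,p,D,m$ as analytic functions of $z\in(0,\bar z]$.
  Their derivatives satisfy
  \begin{equation}
    E_z=-\frac1D,\qquad p_z=-\frac m2,\qquad
    0\leq m_z\leq\frac4m,\qquad 0\leq\frac{D_z}{D}\leq\frac4{m^2}.
  \end{equation}
\end{lem}

\begin{proof}
  The function $y(t)=-\partial_E\wp(t;E)$ solves $y''=12\wp y$, with
  $y\sim t^4/7$ at $0$. Thus $y$ and $y'$ are positive on $(0,r]$. Let
  $L=y'/y$, so that $D=y(r)$ and $m=L(r)$. We have $L'=12\wp-L^2$, hence
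  $(y^2L')'=12y^2\partial_t\wp<0$. Since $y^2L'$ vanishes at $0$, we get
  $L'<0$. This gives $m^2>12z$, and also $L\geq m$ on $(0,r]$. The latter
  bound implies
  \begin{equation}
    \int_0^ty^3\leq\frac{y(t)^3}{3m},\qquad\int_0^ry\leq\frac Dm .
  \end{equation}
  Differentiating the equation for $L$ in $E$ gives
  $(y^2\partial_EL)'=-12y^3$, and therefore
  $-4y/m\leq\partial_EL\leq0$. At $t=r$, this is the bound on $m_z$.
  The leading term of $y$ at $0$ does not depend on $E$, so
  $\partial_E\log D=\int_0^r\partial_EL$ lies in $[-4D/m^2,0]$. This is
  the bound on $D_z$.
\end{proof}

\subsection{Scaling limit of the recursion}

We let $N\to\infty$, and we set
\begin{equation}
  \label{eq:scaling}
  \begin{gathered}
    \varepsilon=\frac rN,\qquad g=\frac1{12+16\mu\varepsilon^4},\qquad
    \nu=\frac{\lambda\varepsilon^4}{3},\\
    R_1=16g+\frac{32}{3}\varepsilon^6E,\qquad
    R=2+2\varepsilon^2a,\qquad h=\frac{\eta\varepsilon^7}{3}.
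  \end{gathered}
\end{equation}
The unknowns are now $(E,a,\eta)$. We have
$\gamma=\frac43\mu\varepsilon^4(1+O(\varepsilon^4))$.
By~\eqref{eq:R1circ}, the value $(E_\varepsilon,a_\varepsilon,0)$ of the
unknowns at $\nu=0$ tends to $(E_0,-2z_0,0)$.

The continuum form of the recursion~\eqref{eq:rec} goes back
to~\cite{BDG03}. We need the following uniform version.

\begin{lem}
  \label{lem:shoot}
  Uniformly for $E$ in a complex neighborhood of $E_0$, we have
  \begin{equation}
    \frac{X-2}{2\varepsilon^2}\longrightarrow z,\qquad
    \frac{\Delta}{4\varepsilon^3}\longrightarrow p .
  \end{equation}
\end{lem}

\begin{proof}
  Put $R_j=2(1-v_j)$. The recursion becomes
  \begin{equation}
    \label{eq:vrec}
    v_{j+1}-2v_j+v_{j-1}=f(v_j),\qquad
    f(v)=\frac{3v^2-4\mu\varepsilon^4(1-2v)}{1-v}.
  \end{equation}
  It also implies that
  $R_j+R_{j+1}-R_jR_{j+1}(1-gR_j-gR_{j+1})$ does not depend on $j$, and
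  so equals $R_1$. With $v=v_j$ and $v'=v_{j+1}$, this reads
  \begin{equation}
    \label{eq:vint}
    16\varepsilon^6E=(v-v')^2-vv'(v+v')
    +\gamma\bigl(2-(1-v)(1-v')(2-v-v')\bigr).
  \end{equation}

  Let $v_j^\circ$ be the solution for $E=E_\varepsilon$. Since
  $\kappa=O(\varepsilon)$, formula~\eqref{eq:Rcirc} gives
  \begin{equation}
    \label{eq:apriori}
    v_j^\circ=\frac2{(j+1)(j+2)}+O(\varepsilon^2),\qquad0\leq j\leq N .
  \end{equation}
  We have $f'(v)=3(1-v)^{-2}-3+O(\varepsilon^4)$ for $|v|\leq1/2$. At
  $v=2/((j+1)(j+2))$, the main term is $12(i+1)/i^2\leq12/j^2$, where
  $i=j(j+3)$. So there is a constant $K$ such that, for small
  $\varepsilon$,
  \begin{equation}
    |f'(v)|\leq c_j:=\frac{12}{j^2}+K^2\varepsilon^2
    \qquad\text{if }|v-v_j^\circ|\leq\varepsilon^2,\quad1\leq j\leq N.
  \end{equation}
  The sequence $b_j=j^4e^{K\varepsilon j}$ satisfies
  \begin{equation}
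    b_{j+1}+b_{j-1}\geq(2+12/j^2)\cosh(K\varepsilon)\,b_j\geq(2+c_j)\,b_j .
  \end{equation}
  Let $e_j=v_j-v_j^\circ$, so that $e_0=0$ and
  $|e_1|=\frac{16}3\varepsilon^6|E-E_\varepsilon|$. In a small enough
  neighborhood of $E_0$, we have $|e_1|b_N\leq\varepsilon^2$ for all
  large $N$. If $j<N$ and $|e_i|\leq|e_1|b_i$ for all $i\leq j$, then
  \begin{equation}
    |e_{j+1}-e_j|\leq|e_1|+\sum_{i=1}^jc_i|e_i|\leq|e_1|\,(b_{j+1}-b_j).
  \end{equation}
  By induction, $|e_j|\leq|e_1|b_j\leq\varepsilon^2$ for all $j\leq N$.
  Thus~\eqref{eq:apriori} holds for $v_j$ as well, uniformly in $E$.

  Consider the function which takes the value $v_j/(2\varepsilon^2)$ at
  $t=j\varepsilon$. On each interval $[t_0,r]$ with $t_0>0$ it is
  bounded. By~\eqref{eq:vrec} so are its second difference quotients,
  hence also its first ones. By the Arzel\`a--Ascoli theorem, it
  converges along subsequences together with its first difference
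  quotients. By~\eqref{eq:vrec}, \eqref{eq:vint} and~\eqref{eq:apriori},
  any limit solves~\eqref{eq:wp} and is $t^{-2}+O(1)$, so it is
  $\wp(\cdot\,;E)$. Since $X=2+4\mu\varepsilon^4+(v_{N-1}+v_N)/2$ and
  $\Delta=v_{N-1}-v_N$, the two limits hold for each $E$. The functions
  involved are holomorphic in $E$ and uniformly bounded, so the
  convergence is locally uniform.
\end{proof}

\subsection{The continuum equations}

We introduce the notations
\begin{equation}
  \label{eq:wuJ}
  w=\sqrt{z-a},\qquad
  u=\frac34\Bigl(w+\frac zw\Bigr)+\frac{\eta}{16w^6},\qquad
  J=\partial_Ep-u\,\partial_Ez=D\Bigl(u+\frac m2\Bigr).
\end{equation}

\begin{prop}
  \label{prop:continuum}
  For $\lambda$ near $0$, the system
  \begin{equation}
    \label{eq:cont}
    p=\frac{3zw-w^3}{2}-\frac{3\eta}{16w^4},\qquad
    \mu=\frac34a^2+\frac{\eta}{2w^3},\qquad
    \eta J=\lambda
  \end{equation}
  has a unique solution $(E,a,\eta)$ near $(E_0,-2z_0,0)$. It is
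  analytic in $\lambda$ and, for all $k\geq2$,
  \begin{equation}
    \label{eq:coeff}
    [\lambda^k]E=\frac{1}{2\sqrt{3\pi}\;k!}
    \int_0^\infty A^{k-5/2}e^{-\mu A}\,\pi_{k+1}(A)\,dA .
  \end{equation}
\end{prop}

\begin{proof}
  The point $(E_0,-2z_0,0)$ is a solution for $\lambda=0$. The Jacobian
  matrix there is triangular, and its diagonal entries are $J$, $3z_0$
  and $J$ up to signs. They are nonzero by Lemma~\ref{lem:riccati}, so
  the inverse function theorem applies.

  Let us check that~\eqref{eq:cont} is the limit of~\eqref{eq:lattice}.
  Integrating the polynomial part of $\varphi'$ in~\eqref{eq:phiG}
  gives
  \begin{multline}
    \label{eq:Gexplicit}
    4g\sqrt Y\,G(Y)=2(6gY-1)(Y-R)^{1/2}-4g(Y-R)^{3/2}\\
    -hX^{3/2}\int_0^R\frac{(X+s/2)\,ds}{(X-s)^{5/2}(Y-s)^{1/2}}.
  \end{multline}
  Put $Y=2+2\varepsilon^2\zeta$ and $s=2+2\varepsilon^2\xi$. By
  Lemma~\ref{lem:shoot} and dominated convergence,
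  \begin{equation}
    \frac{G(Y)}{4\varepsilon^3}\longrightarrow
    U(\zeta)=\Bigl(\zeta+\frac a2\Bigr)\sqrt{\zeta-a}
    -\frac{3\eta}{8}\int_{-\infty}^a\frac{d\xi}{(z-\xi)^{5/2}(\zeta-\xi)^{1/2}},
  \end{equation}
  uniformly for $(E,a,\eta,\zeta)$ in a complex neighborhood of
  $(E_0,-2z_0,0,\bar z)$. All functions being holomorphic, their
  derivatives converge too. One finds that $U(z)$ is the right-hand side
  of the first equation of~\eqref{eq:cont}, and that $U'(z)=u$. Hence
  \begin{equation}
    \begin{gathered}
      \frac{\Delta-G(X)}{4\varepsilon^3}\longrightarrow p-U(z),\qquad
      \frac{3(\varphi(R)-1)}{4\varepsilon^4}\longrightarrow
      \mu-\frac34a^2-\frac\eta{2w^3},\\
      \frac3{\varepsilon^4}\,8gX^2h\bigl(\dot\Delta-G'(X)\dot X\bigr)
      \longrightarrow\eta J,
    \end{gathered}
  \end{equation}
  uniformly near $(E_0,-2z_0,0)$. Each coefficient of a power series
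  solution is a polynomial in the derivatives of the system at the base
  point and in the entries of the inverse Jacobian matrix. So the
  coefficients in $\lambda$ of the rescaled lattice solution converge to
  those of the solution of~\eqref{eq:cont}.

  It remains to identify the limit for $E$. Let $\pi_{k+1}^{n,N}$ be the
  probability that $k+1$ independent uniform corners of a uniform rooted
  quadrangulation with $n$ faces have disjoint balls. By invariance
  under rerooting, we may take the root as one of them. By the
  definition of $F$, for $k\geq1$ the lattice value of $[\lambda^k]E$ is
  \begin{equation}
    \label{eq:riemann}
    \frac{3}{32\,\varepsilon^6}\sum_{n\geq1}Q_ng^n\,
    \frac{A_n^k}{k!}\,\pi_{k+1}^{n,N},\qquad A_n=\frac43n\varepsilon^4 .
  \end{equation}
  Suppose that $A_n\to A>0$. Then $(12g)^n\to e^{-\mu A}$, and
  $\varepsilon\sim(3A/4n)^{1/4}$. The law of the smallest distance among
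  $k+1$ points of the Brownian sphere of unit area has at most countably
  many atoms. So~\eqref{eq:sandwich} and the theorem of Le~Gall and
  Miermont give $\pi_{k+1}^{n,N}\to\pi_{k+1}(A)$ for all but countably
  many $A$. By~\eqref{eq:tutte}, the sum~\eqref{eq:riemann} is the
  integral of a step function which converges almost everywhere to the
  integrand of~\eqref{eq:coeff}, constant included. For $k\geq2$, it is
  dominated by a multiple of $A^{-1/2}e^{-\mu A/2}$, and the result
  follows.
\end{proof}

\section{Solving the continuum equations}
\label{sec:solve}

\subsection{Following the solution}

We keep $\mu$ and $r$ fixed, and we take $z\in(0,\bar z]$ and $w>0$ as
coordinates. Then $a=z-w^2$, and the second equation
of~\eqref{eq:cont} gives $\eta=2w^3(\mu-\frac34a^2)$. The first equation
becomes
\begin{equation}
  \Psi(z,w):=\frac{30zw^2-7w^4+9z^2-12\mu}{32w}-p(z)=0,
\end{equation}
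and the third one defines $\lambda$. In terms of the dimensionless
quantities
\begin{equation}
  \alpha=-\frac a{w^2},\qquad\theta=\frac{\eta}{2w^7},
\end{equation}
we have, on the curve $\Psi=0$,
\begin{equation}
  \label{eq:dimless}
  z=w^2(1-\alpha),\qquad
  \mu=w^4\Bigl(\theta+\frac34\alpha^2\Bigr),\qquad
  p=w^3\Bigl(1-\frac32\alpha-\frac38\theta\Bigr).
\end{equation}
Setting $c=w(\frac32-\frac34\alpha)+\frac m2$, we compute
\begin{equation}
  \label{eq:partials}
  \Psi_z=c+\frac3{16}\alpha w,\qquad
  \Psi_w=-\frac38w^2(\alpha-\theta).
\end{equation}
Since $\alpha<1$ we have $\Psi_z>0$, so the curve is locally the graph
of an analytic function $z(w)$, with
\begin{equation}
  \label{eq:dzdw}
  \frac{dz}{dw}=\frac{3w^2(\alpha-\theta)}{8\,\Psi_z}.
\end{equation}
The solution for $\lambda=0$ is the point $z=\bar z$,
$w=\bar w:=\sqrt{\bar z+2z_0}$, at which $\theta=0$ and
$0<\alpha<2/3$. We follow the curve from there with $w$ decreasing.

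\begin{lem}
  \label{lem:branch}
  There exists $w_c\in(0,\bar w)$ such that $z(w)$ is analytic on
  $[w_c,\bar w]$, with $0<\theta<\alpha<2/3$ on $(w_c,\bar w)$ and
  $0<\theta=\alpha<2/3$ at $w_c$. The derivative $dz/dw$ is positive on
  $(w_c,\bar w]$ and has a simple zero at $w_c$.
\end{lem}

\begin{proof}
  Consider a point of the curve with $0\leq\theta\leq\alpha$. Then
  $\alpha>0$ since $\mu>0$. As $p>0$, the relations~\eqref{eq:dimless}
  give $\alpha<2/3$, and then $w^4>\mu$ and $z>w^2/3$. Moreover
  $\Psi_z\geq9w/8$, so that $0\leq dz/dw\leq2w/9$ and
  $da/dw=dz/dw-2w<0$. Since $a<0$, the quantity
  $\theta w^4=\mu-\frac34a^2$ increases as $w$ decreases.

  In particular, the conditions $0<z<\bar z$ and $0<\theta<\alpha$ hold
  for $w$ slightly below $\bar w$. Let $(w_c,\bar w)$ be the largest
  interval to which $z(w)$ extends under these conditions. There, $z$ is
  monotone, while $w$ and $z$ are bounded away from $0$. So $w_c>0$, and
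  $z(w)$ extends analytically across $w_c$. At $w_c$ we still have
  $0<z<\bar z$ and $\theta>0$, hence $\theta=\alpha$ by maximality.
  Finally, the derivative of $w^4(\alpha-\theta)=-aw^2+\frac34a^2-\mu$
  is $-2aw+(\frac32a-w^2)\,da/dw>0$, so the zero is simple.
\end{proof}

The condition $\theta=\alpha$ is the limiting form of $\varphi'(R)=0$,
which expresses that the bipartite maps lying between the tiles are
critical. A branched polymer phase would show up as a maximum of
$\lambda$ before this point. The next lemma rules it out.

\begin{lem}
  \label{lem:monotone}
  The ratio $\Lambda(w)=d\lambda/dE$, taken along the curve, is analytic
  and positive on $[w_c,\bar w]$. It satisfies $\Lambda'(w_c)>0$.
\end{lem}

\begin{proof}
  Differentiating the expressions of $\eta$ and $u$ gives
  \begin{equation}
    \begin{split}
      d\eta&=3\alpha w^5\,dz-6w^6(\alpha-\theta)\,dw,\\
      du&=\frac34(\alpha-\theta)\,dw+\frac{3\,dz}{4w}+\frac{d\eta}{16w^6}.
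    \end{split}
  \end{equation}
  We eliminate $(\alpha-\theta)\,dw$ using~\eqref{eq:partials}
  and~\eqref{eq:dzdw}, and get
  \begin{equation}
    \label{eq:detadu}
    d\eta=-16w^4c\,dz,\qquad
    du=\Bigl(\frac c{w^2}+\frac{6+3\alpha}{8w}\Bigr)dz .
  \end{equation}
  Write $\lambda=\eta Db$, where $b=u+m/2=c+\eta/(16w^6)$. Since
  $dz=-D\,dE$, we obtain
  \begin{equation}
    \label{eq:Lambda}
    \Lambda=D^2\left[16w^4c^2-\eta\Bigl(\frac{6+3\alpha}{8w}
      +\frac{m_z}{2}+b\,\frac{D_z}{D}\Bigr)\right],
  \end{equation}
  which is analytic on $[w_c,\bar w]$.

  On this interval we have $0\leq\theta\leq\alpha<2/3$ and $z>w^2/3$.
  Lemma~\ref{lem:riccati} gives $m>2w$, hence
  \begin{equation}
    c>2w,\qquad\frac{m_z}{2}\leq\frac1w,\qquad\frac{D_z}{D}\leq\frac1{w^2}.
  \end{equation}
  We also have $(6+3\alpha)/(8w)\leq1/w$, $0\leq\eta\leq\frac43w^7$ and
  $b=c+\theta w/8\leq2c$. The term subtracted in~\eqref{eq:Lambda} is
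  thus at most $\frac43w^5(2w+2c)\leq4w^5c\leq2w^4c^2$. Therefore
  $\Lambda\geq14w^4c^2D^2>0$.

  At $w_c$ we have $dz/dw=0$. So all functions of $z$ are stationary
  there, and by~\eqref{eq:detadu} so are $\eta$ and $b$. We write
  \begin{equation}
    w^2c=bw^2-\frac{\eta}{16w^4},\qquad
    \frac{6+3\alpha}{8w}=\frac9{8w}-\frac{3z}{8w^3}.
  \end{equation}
  At $w_c$, the first quantity has a positive derivative, and the second
  has the negative derivative $-9\alpha/(8w^2)$. Hence
  $\Lambda'(w_c)>0$.
\end{proof}

\begin{rem}
  Formula~\eqref{eq:Lambda} offers a check. At $\lambda=0$ one has
  $Dc=J=1/(2p)$ and $p=(z-z_0)w$, so that
  $dE/d\lambda=3z_0/\sinh^2(2r\sqrt{3z_0})$. This is the known two-point
  function~\cite{AmWa95,BDG03} for two points at distance larger than
  $2r$, although our equations only involve $\wp$ at the distance $r$.
\end{rem}

\subsection{The critical line}

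We now let $\mu$ vary, and denote by $\lambda_c(\mu)$ the value of
$\lambda$ at $w_c$. We also set
\begin{equation}
  \label{eq:Phi}
  \tilde Z_A(\lambda)=\sum_{k\geq0}\frac{(\lambda A)^k}{k!}\pi_{k+3}(A),
  \qquad
  \Phi(\mu,\lambda)=\int_0^\infty A^{-1/2}e^{-\mu A}\,\tilde Z_A(\lambda)\,dA .
\end{equation}
Since $Z_A'''=A^3\tilde Z_A$, the function $\Phi$ is the left-hand side
of~\eqref{eq:exponent}.

\begin{prop}
  \label{prop:sing}
  The function $\lambda_c$ is analytic on $(0,\infty)$, with
  $\lambda_c'>0$. For $\lambda\geq0$, the integral $\Phi(\mu,\lambda)$ is
  finite if and only if $\lambda<\lambda_c(\mu)$. As $(\mu,\lambda)$
  tends from this region to a point of the curve
  $\lambda=\lambda_c(\mu)$, the product
  $\Phi(\mu,\lambda)\sqrt{\lambda_c(\mu)-\lambda}$ has a finite positive
  limit.
\end{prop}

\begin{proof}
  The functions $z$, $\lambda$ and $\Lambda$ are jointly analytic in
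  $(w,\mu)$. Since $w_c$ is the first zero of $\alpha-\theta$ and is
  simple, $w_c$ and $\lambda_c$ are analytic in $\mu$.

  By Lemmas~\ref{lem:branch} and~\ref{lem:monotone}, the derivative
  $d\lambda/dw=-(\Lambda/D)\,dz/dw$ is negative on $(w_c,\bar w]$ and has
  a simple zero at $w_c$. So the function $E(\lambda)$ of
  Proposition~\ref{prop:continuum} continues analytically along
  $[0,\lambda_c)$, and $\lambda_c-\lambda$ is $(w-w_c)^2$ times a positive
  analytic function of $(w,\mu)$. Furthermore,
  \begin{equation}
    E''(\lambda)=-\frac{\Lambda'(w)}{\Lambda(w)^2\,d\lambda/dw}
  \end{equation}
  is, near $w_c$, a positive analytic function divided by $w-w_c$. Hence
  $E''(\lambda)\sqrt{\lambda_c-\lambda}$ has a finite positive limit at
  each point of the critical curve.

  By~\eqref{eq:coeff}, the Taylor series of $2\sqrt{3\pi}\,E''$ at $0$ is
  the power series $\Phi(\mu,\cdot)$, which has nonnegative coefficients.
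  By Pringsheim's theorem~\cite[Theorem~IV.6]{FlSe09}, such a series is
  singular at its radius of convergence. This radius is therefore
  $\lambda_c$, and $\Phi=2\sqrt{3\pi}\,E''$ on $[0,\lambda_c)$. By
  monotonicity, $\Phi$ is infinite for $\lambda\geq\lambda_c$.

  Finally, by H\"older's inequality, the set of $(\mu,\log\lambda)$ where
  $\Phi$ is finite is convex, so $\log\lambda_c$ is concave. It tends to
  infinity, because $\tilde Z_A\leq e^{\lambda A}$ gives
  $\lambda_c(\mu)\geq\mu$. Its derivative is thus positive everywhere.
\end{proof}

\begin{prop}
  \label{prop:param}
  The value of $\alpha$ at $w_c$ defines an increasing bijection
  $\mu\mapsto\alpha$ from $(0,\infty)$ onto $(0,\alpha_\infty)$. The
  relations~\eqref{eq:eos} hold with $(P,\lambda)$ replaced by
  $(\mu,\lambda_c(\mu))$, and $\lambda_c(\mu)\to0$ as $\mu\to0$.
\end{prop}

\begin{proof}
  For $\theta=\alpha$, the relations~\eqref{eq:dimless} and
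  $E=p^2-z^3+\mu z$ give
  \begin{equation}
    \label{eq:critvalues}
    \begin{gathered}
    \mu=w^4\beta(\alpha),\qquad
    p=w^3\Bigl(1-\frac{15}8\alpha\Bigr),\qquad
    u=w\Bigl(\frac32-\frac58\alpha\Bigr),\\
    E=w^6\,\frac{16\alpha+17\alpha^2+16\alpha^3}{64}.
    \end{gathered}
  \end{equation}
  From these expressions we compute
  \begin{equation}
    \label{eq:discr}
    27E^2-4\mu^3=\frac{w^{12}\alpha^2}{4096}
    \bigl(6912-1696\alpha-15237\alpha^2-12960\alpha^3\bigr).
  \end{equation}
  This is positive since $E>E_0$, hence $\alpha<\alpha_\infty$. Rescaling
  $x$ by $w^2$ in~\eqref{eq:time} gives $rw=\tau(\alpha)$, and so
  $\mu r^4=\beta(\alpha)\tau(\alpha)^4$.

  Next, we differentiate~\eqref{eq:time} and $p^2=z^3-\mu z+E$ in $E$, at
  fixed $r$ and $\mu$. We get $D=p\,I(\alpha)/(2w^7)$ and
  $2p\,\partial_Ep=1+(\mu-3z^2)D$. By~\eqref{eq:critvalues} we have
  $\mu-3z^2+2pu=\mu/8$, and therefore
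  \begin{equation}
    J=\frac{1+(\mu-3z^2+2pu)D}{2p}
    =\frac1{2w^3}\left(\frac8{8-15\alpha}+\frac{\beta(\alpha)I(\alpha)}{16}\right).
  \end{equation}
  Multiplying by $\eta=2\alpha w^7$ gives the second relation
  of~\eqref{eq:eos}.

  The map $\mu\mapsto\alpha$ is continuous, and it is injective since
  $\alpha$ determines $\mu$. Its range is thus an open interval, at the
  ends of which $\beta\tau^4$ tends to $0$ and to $\infty$. As
  $\beta\tau^4$ is continuous and positive on $(0,\alpha_\infty)$, these
  ends are $0$ and $\alpha_\infty$. As $\alpha\to0$ we have $\tau\to1$
  and $I\to2/7$, so that both $\mu$ and $\lambda_c$ tend to $0$.
\end{proof}

\subsection{Existence of the pressure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Propositions~\ref{prop:sing} and~\ref{prop:param}, $\lambda_c$ is an
  increasing analytic diffeomorphism of $(0,\infty)$. Fix $\lambda>0$ and
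  let $P=\lambda_c^{-1}(\lambda)$. Then $P$ is analytic in $\lambda$ and
  satisfies~\eqref{eq:eos}. Since $\lambda_c'(P)>0$,
  Proposition~\ref{prop:sing} also gives~\eqref{eq:exponent}. It remains
  to show that $P$ is the limit in~\eqref{eq:Zdef}.

  Karamata's theorem~\cite[Section~XIII.5]{Fel71} states that if the
  Laplace transform of a positive measure on $[0,\infty)$ is equivalent
  to $Cs^{-1/2}$ as $s\downarrow0$, then the mass of $[0,A]$ is
  equivalent to $2C\sqrt{A/\pi}$. Hence
  \begin{equation}
    \int_0^At^{-1/2}e^{-Pt}\,\tilde Z_t(\lambda)\,dt
    \sim2C(\lambda)\sqrt{A/\pi}\qquad\text{as }A\to\infty .
  \end{equation}
  Recall that $\tilde Z_t$ is nondecreasing in $t$. The integral over
  $[A,A+1]$ is $O(\sqrt A)$, so $\tilde Z_A=O(Ae^{PA})$. For $0<s<1$, the
  integral over $[sA,A]$ is of order $\sqrt A$, and it is at most
  $2\sqrt A\,e^{-sPA}\tilde Z_A$. Letting $s\to1$, we conclude that
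  $A^{-1}\log\tilde Z_A\to P$. The same holds for $Z_A$, because
  \begin{equation}
    \tilde Z_A\leq Z_A\leq1+\lambda A+(\lambda A)^2+(\lambda A)^3\tilde Z_A .
    \qedhere
  \end{equation}
\end{proof}

\section{Limiting statistics of the gas}
\label{sec:stats}

\subsection{Low and high activity}

We first prove~\eqref{eq:ends}. The functions $\tau$ and $I$ are
analytic at $\alpha=0$, with $\tau(0)=1$ and $I(0)=2/7$.
By~\eqref{eq:eos} we get $\lambda r^4=\alpha+O(\alpha^2)$ and
\begin{equation}
  \frac P\lambda=1+\Bigl(\frac34-\frac{15}8-\frac1{56}\Bigr)\alpha+O(\alpha^2)
  =1-\frac87\alpha+O(\alpha^2),
\end{equation}
which is the first estimate.

For the second one, write $V_\alpha(x)=(x-x_0)^2(x+2x_0)+\delta$ with
$x_0=\sqrt{\beta(\alpha)/3}$. By~\eqref{eq:discr}, $\delta$ tends to $0$
as $\alpha\uparrow\alpha_\infty$. In this limit $x_0\to0.492\ldots$
while $1-\alpha\to0.476\ldots$, so the double root forms inside the
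domain of integration. It follows that
$\tau\sim\log(1/\delta)/(2\sqrt{3x_0})$ and that $I$ is of order
$1/\delta$. Since $\alpha_\infty<8/15$, we obtain
$\log\lambda\sim\log(1/\delta)$, and
$Pr^4=3x_0^2\tau^4\sim(\log\lambda)^4/48$.

\subsection{The number of discs, and the smallest distance between many points}

Let $K_A$ be the number of discs at area $A$ and activity $\lambda$.
Thus $K_A=k$ with probability $(\lambda A)^k\pi_k(A)/(k!\,Z_A(\lambda))$.

\begin{cor}
  As $A\to\infty$, the ratio $K_A/A$ converges in probability to
  $\lambda P'(\lambda)$, which is an increasing analytic bijection of
  $(0,\infty)$. For every $\rho>0$ we have
  \begin{equation}
    \lim_{A\to\infty}\frac1A\log\pi_{\lfloor\rho A\rfloor}(A)
    =P(\lambda)-\rho-\rho\log\frac\lambda\rho,
  \end{equation}
  where $\lambda$ is determined by $\lambda P'(\lambda)=\rho$.
\end{cor}

\begin{proof}
  The function $s\mapsto P(e^s)$ is convex, as a limit of convex
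  functions. It is analytic and, by~\eqref{eq:ends}, its derivative tends
  to $0$ at $-\infty$ and to $\infty$ at $+\infty$. So this derivative is
  an increasing bijection onto $(0,\infty)$.

  The quantity $A^{-1}\log\mathbb E[e^{sK_A}]$ tends to
  $P(\lambda e^s)-P(\lambda)$, which is finite and differentiable on
  $\mathbb R$. By the G\"artner--Ellis
  theorem~\cite[Theorem~2.3.6]{DeZe98}, $K_A/A$ satisfies a large
  deviation principle whose rate is the Legendre transform of this limit.
  This gives the convergence in probability. It also gives, for
  $0<\rho_1<\rho_2$,
  \begin{equation}
    \frac1A\log\sum_{\rho_1A\leq k\leq\rho_2A}\frac{A^k}{k!}\pi_k(A)
    \longrightarrow\max_{[\rho_1,\rho_2]}\psi,\qquad
    \psi(\rho)=\min_{s\in\mathbb R}\bigl(P(e^s)-\rho s\bigr).
  \end{equation}
  We apply this to short intervals on each side of $\rho$. As $\psi$ is
  continuous and $\pi_k$ is monotone in $k$, Stirling's formula shows that
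  $A^{-1}\log\pi_{\lfloor\rho A\rfloor}(A)$ tends to
  $\psi(\rho)+\rho\log\rho-\rho$.
\end{proof}

\section{Conclusion}
\label{sec:conc}

We have computed the pressure of hard discs on the Brownian sphere, and
shown that it is analytic at every positive activity. Several questions
remain open.

First, the curve~\eqref{eq:eos} continues to negative $\alpha$. By
analogy with~\cite{Sta90,BDG02}, we expect it to end there at a
Lee--Yang edge singularity, which should fix the radius of convergence
of the Mayer series. We have not proved this.

Second, the decomposition of Section~\ref{sec:lattice} extends to
mixtures, with one geometric sequence of face weights for each radius.
Deciding whether some mixture has a phase transition calls for a version
of Lemma~\ref{lem:monotone} in several variables.

Third, the exponent in~\eqref{eq:exponent} suggests that the surface,
weighted by the gas, still looks like a Brownian sphere at scales much
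larger than $r$. Our method does not control distances on these scales.

Finally, for a frozen sample of the surface, Jensen's inequality only
gives $P(\lambda)$ as an upper bound on the pressure. We do not know
whether this quenched model has a phase transition.

\end{document}
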